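\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\V{\mathbb V}\def\A{\mathbb A}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cT{\mathcal T}\def\cY{\mathcal Y}\def\cU{\mathcal U}
\def\m{\mathsf m}\def\eps{\epsilon}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\begin{document}
\title{\bf Ohm's law for Liouville quantum gravity\\ and the spacing of Liouville eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $\gamma\in(0,2)$ the eigenvalues of Liouville Brownian motion do not have GOE spacings. This disproves a conjecture of Berestycki and Wong. Any deterministic limit $F$ of the empirical spacing law must satisfy
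$$\int \min(s,L)\,F(ds)\le 1-e^{-L}\quad\text{for all }L>0,$$
where the right side is the Poisson value. The proof rests on an Ohm's law for waves in Liouville quantum gravity: the transmission through an annulus of modulus $M$ is $O(1/M)$, uniformly in the frequency.
\end{abstract}

\section{Introduction}

Let $h$ be the Dirichlet Gaussian free field (GFF) on $\V=(0,1)^2$. Fix $\gamma\in(0,2)$, and let $\mu=\lim_{t\to0}t^{\gamma^2/2}e^{\gamma h_t(x)}dx$ be the Liouville quantum gravity (LQG) measure. The Liouville heat kernel is $\sum_n e^{-\lambda_nt/2}f_n(x)f_n(y)$, where
$$-\Delta f_n=\lambda_nf_n\,\mu,\qquad f_n\in H^1_0(\V),\qquad 0<\lambda_1\le\lambda_2\le\cdots.$$
Berestycki and Wong \cite{BW} proved Weyl's law: for a constant $c_\gamma>0$,
\begin{equation}\label{weyl}
E^{-1}\#\{n:\lambda_n\le E\}\to c_\gamma\mu(\V)\quad\text{in probability as }E\to\infty.
\end{equation}
The normalized spacings are therefore $\mathsf s_n=c_\gamma\mu(\V)(\lambda_{n+1}-\lambda_n)$. They conjectured that the empirical law of $\mathsf s_1,\dots,\mathsf s_N$ converges in probability to the spacing law of the Gaussian orthogonal ensemble (GOE); see also \cite[Section 4.5]{B}.

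\begin{theorem}\label{main}
For every $\gamma\in(0,2)$ and all $L,\varepsilon>0$,
$$\liminf_{N\to\infty}\P\Big(\frac1N\sum_{n\le N}\min(\mathsf s_n,L)\le1-e^{-L}+\varepsilon\Big)>0.$$
Hence any deterministic limit in probability $F$ of the empirical spacing law, even along a subsequence, satisfies $\int\min(s,L)F(ds)\le1-e^{-L}$ for all $L$. In particular $F$ is not the GOE law.
\end{theorem}

For the last assertion, note that the inequality forces $F([0,L])\ge L/2-O(L^2)$, whereas the GOE law gives mass $O(L^2)$ to $[0,L]$ \cite{Me}.

We now state the main estimate. A complex measure $\nu$ on $\V$ is \emph{admissible} if $|\nu|(B(x,t))\le Ct^{c}$ for some $C,c>0$ and all $x,t$. It is \emph{passive} if, in addition, $A=\Im\nu$ is nonnegative and charges every open subset of some disc. We call $A$ the absorption.

Let $\A=\{R_1<|x-x_0|<R_2\}$, with $\overline{B(x_0,R_2)}\subset\V$, and put $M=\log(R_2/R_1)$. A \emph{termination} is a passive measure $\nu_0$ on $\V\setminus\A$ that is a function of $h|_{\V\setminus\A}$ and of independent randomness. Let $A_0=\Im\nu_0$, and let $G$ be the Dirichlet Green function of $-\Delta-E\mu|_\A-\nu_0$. The \emph{transmission} through $\A$ at energy $E$ is
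$$\cT=4\int_{|x-x_0|\le R_1}\int_{|y-x_0|\ge R_2}|G(x,y)|^2A_0(dy)A_0(dx).$$

\begin{theorem}\label{ohm}
There is $C=C(\gamma)$ with the following property. For each $\A$ with $M\ge10$ there are events $\Omega_E$, determined by $h|_\A$, with $\P(\Omega_E)\to1$, such that for all large $E$, uniformly over terminations,
$$\E[\cT\,1_{\Omega_E}]\le C/M.$$
\end{theorem}

Some comments are in order.
\begin{itemize}
\item $\cT$ is the Landauer conductance, that is, the effective number of channels that cross $\A$. For Lebesgue measure in place of $\mu$ it can be of order $\sqrt E$. Theorem \ref{ohm} bounds it by a multiple of $2\pi/M$, the electrical conductance of $\A$.
\item No lower bound on $\gamma$, the strength of the disorder, is needed.
\item Equality in the bound on $F$ holds for the exponential law. We expect this to be the true limit, but we do not prove that a limit exists. The probability in Theorem \ref{main} is shown only to be bounded below.
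\end{itemize}

\subsection{Background and related results}

Ding, Zeitouni and Zhang \cite{DZZ} showed that the short-time decay of the Liouville heat kernel is governed by the Liouville graph distance. For $\gamma=\sqrt{8/3}$, bounds that are sharp up to logarithms appear in \cite{AKKM}. Such estimates concern the resolvent at large negative energy, where positivity is available. We work at large positive energy, where waves interfere. From \cite{DZZ} we take the idea of partitioning into dyadic squares of comparable LQG mass.

Besides \eqref{weyl}, known spectral results include a second term for the expected heat trace \cite{BK}, and simplicity of the spectrum and existence of joint eigenvalue densities \cite{Cai}. None of these describes the spectrum at the scale of one spacing.

The GOE conjecture is modeled on the prediction of \cite{BGS} for chaotic systems. Our results point instead toward the scaling theory of planar disordered media \cite{AALR}. Pure point spectrum for the Anderson model on $\mathbb Z^2$ is the subject of the recent preprint \cite{OAI}, which we do not use.

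Several of our ingredients are classical. Averaging over a Cauchy potential is equivalent to adding absorption \cite{Ll}. Absorbers that reinject what they absorb are B\"uttiker's voltage probes \cite{Bu,BB}. Lemma \ref{avg} is a form of spectral averaging \cite{SW,AENSS}. That independent components destroy level repulsion is the mechanism of \cite{BR}.

\subsection{A word on the strategy and organization}

For a passive measure with Green function $G$ and absorption $A$, and for a real function $u$, put
\begin{equation}\label{energy}
\cE(u)=\iint(u(x)-u(y))^2|G(x,y)|^2A(dx)A(dy).
\end{equation}
If $u=0$ inside $\A$ and $u=1$ outside, then $\cT\le2\cE(u)$. When every region of LQG mass $1/E$ absorbs, $\cE(u)$ is comparable at most to $\int|\nabla u|^2$. Moreover, replacing a rank one absorber by a real Cauchy potential cannot increase the mean of $\cE(u)$. This uses the symmetry of $G$. So we would like to obtain the true measure from an absorbing one by such replacements.

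There are two obstacles. First, $\mu$ is positive and has no rank one component. In Section \ref{sec-close} we imitate small Cauchy values by changing the mass of a tiny disc, and large values of either sign by a rare resonant ``dumbbell''. Second, LQG is inhomogeneous. Section \ref{sec-ohm} deals with this, places the absorbers inside the GFF, and proves Theorem \ref{ohm}. In Section \ref{sec-space} we move almost all the mass into many discs behind annuli of large modulus, which is an absolutely continuous change of law. The discs then contribute almost independently to the spectrum. Section \ref{sec-prelim} contains preliminaries.

\subsection{Notation}

Constants $C,c>0$ depend only on $\gamma$ and on exponents already fixed, unless stated otherwise. For a disc or square $B$, $tB$ is its concentric dilate. A square $Q$ has side $s_Q$ and center $z_Q$. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ for the trace, Hilbert--Schmidt and operator norms, and $Y^T$ for the transpose.

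\section{Preliminaries}\label{sec-prelim}

\subsection{The field and its measure}

We use the following standard facts \cite{BP,RV}. The GFF has the domain Markov property, and $\mu_{h+f}=e^{\gamma f}\mu_h$ for continuous $f$. With $(f,f)_\nabla=\frac1{2\pi}\int|\nabla f|^2$, the law of $h+f$ has density $\exp((\cdot,f)_\nabla-\frac12(f,f)_\nabla)$ with respect to that of $h$. The measure $\mu$ is a.s.\ admissible.

Put $\varkappa=2+\gamma^2/2$. If $\tilde h$ is a Dirichlet GFF in a disc $B$ of radius $s$, and $B(x,\tau s)\subset\frac9{10}B$, then
\begin{equation}\label{mom}
\E\big(s^{-\varkappa}\mu_{\tilde h}(B(x,\tau s))\big)^p\le C_p\,\tau^{\varkappa p-\gamma^2p^2/2},\qquad -\infty<p<4/\gamma^2.
\end{equation}
The exponent exceeds $2$ for $1<p<4/\gamma^2$. Fix $\alpha\in(0,\frac12)$ so that it exceeds $2+2\alpha p$ for some such $p$, and put $\beta=\alpha/2$.

\subsection{Green functions}

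For admissible $\nu$, the logarithmic kernel is bounded and continuous as a map $x\mapsto L^2(|\nu|)$. Hence $H_0^1$ embeds compactly in $L^2(|\nu|)$, and solutions of $-\Delta\psi=\psi\nu$ are continuous.

If $\nu$ is passive, then $-\Delta-\nu:H_0^1\to H^{-1}$ is invertible. Indeed, an element $\psi$ of the kernel has $\int|\psi|^2dA=0$. So it vanishes on a disc and solves the equation with $\Re\nu$ in place of $\nu$. Locally this real equation has a positive solution $\varphi$, and $\operatorname{div}(\varphi^2\nabla(\psi/\varphi))=0$. Unique continuation for planar divergence form equations with bounded measurable coefficients \cite{Al} gives $\psi=0$.

The Green function is symmetric. We have the resolvent identity $G'-G=G'(\nu'-\nu)G$, and
\begin{equation}\label{ward}
\Im G(x,y)=\int G(x,z)\overline{G(y,z)}A(dz).
\end{equation}
Thus the operator $\cG$ on $L^2(A)$ with kernel $G$ is Hilbert--Schmidt and $\|\cG\|\le1$. More generally, if $A\ge yW$ for a measure $W\geq0$, then $\|G\|_{L^2(W)\to L^2(W)}\le1/y$.

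\subsection{Local estimates}

Call $\nu$ \emph{weak} in a disc $B$ of radius $t$ if $|\nu|(B\cap B(x,\tau))\le\delta_0(\tau/t)^\alpha$ for all $x$ and $\tau\le2t$. Here $\delta_0$ is small enough that the Neumann series for the Dirichlet Green function $g_B$ of $-\Delta-\nu$ in $B$ converges. That series gives the following. The difference $g_B(x,y)-\frac1{2\pi}\log(t/|x-y|)$ is bounded and $\beta$-H\"older at scale $t$ on $\frac12B\times\frac12B$. Every bounded solution in $B$ satisfies
\begin{equation}\label{holder}
|\psi(x)-\psi(y)|\le C(|x-y|/t)^\beta\sup_B|\psi|\quad(x,y\in\tfrac12B),\qquad
\int_{B/2}|\nabla\psi|^2\le C\sup_B|\psi|^2.
\end{equation}
We say that $B$ is \emph{$w$-controlled} by a measure $W\geq0$ if $\nu$ is weak in $B$ and every bounded solution in $B$ satisfies $\sup_{B/4}|\psi|^2\le w^{-1}\int_B|\psi|^2dW$.

\begin{lemma}\label{sample}
Let $\nu$ be weak in a disc $B$ of radius $t$, and let $d(x)=\operatorname{dist}(x,\partial B)$.

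(a) For each $D$ there are $c_0,C$ such that, if $W(B(x,c_0d(x)))\ge w(d(x)/t)^D$ for all $x\in B$, then bounded solutions satisfy $\sup_{B/2}|\psi|^2\le Cw^{-1}\int_B|\psi|^2dW$.

(b) If $\nu$ is passive and $B$ is $w$-controlled by $A$, with $w\le1$, then $|G(x,y)-g_B(x,y)|$ and $\Im G(x,x)$ are at most $C/w$ for $x,y\in\frac14B$. Moreover $\psi=G(fA)$ satisfies
$$\int_{B/8}|\nabla\psi|^2\le Cw^{-1}\int_B(|\psi|^2+|f|^2)\,dA.$$
\end{lemma}
\begin{proof}
(a) Let $x$ maximize $d^{D/2}|\psi|$. Then $|\psi|\le2^{D/2}|\psi(x)|$ on $B(x,d(x)/2)$. By \eqref{holder}, $|\psi|\ge|\psi(x)|/2$ on $B(x,c_0d(x))$ if $c_0$ is small. Hence $\int_B|\psi|^2dW\ge\frac w4(d(x)/t)^D|\psi(x)|^2$, which gives the claim.

(b) The function $\psi=G(\cdot,y)-g_B(\cdot,y)$ is a bounded solution. By \eqref{ward}, its norm in $L^2(A|_B)$ is at most $(\Im G(y,y))^{1/2}+C$. Also $\Im G(y,y)\le|\psi(y)|+C$. Control gives both bounds. For the last claim, subtract $g_B(fA)$, whose supremum and Dirichlet norm are at most $C\|f\|_{L^2(A|_B)}$, and apply \eqref{holder} in $\frac14B$.
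\end{proof}

\subsection{Spectral averaging}

Let $\nu$ be passive, let $W\ge0$ be admissible, and let $G_z$ be the Green operator of $\nu+zW$ for $\Im z\ge0$. Let $\E_I$ denote the average over $v\in I=[v_0-\varrho,v_0+\varrho]$, and put $G_*=G_{v_0+i\varrho}$.

\begin{lemma}\label{avg}
Suppose $\|G_v\|_{L^2(W)\to L^2(W)}\le\Gamma$ for $v\in I$. Let $\Psi$ be a bounded map from an $L^2$ space to $H^{-1}$, and put $\mathsf J=\tr(\Psi^*\Im G_*\Psi)$. Then, for $0\le y\le\varrho$,
$$\E_I\tr(\Psi^*\Im G_{v+iy}\Psi)\le C\mathsf J,\qquad \E_I\|\Psi^T(G_v-G_*)\Psi\|_1\le C\mathsf J\log(2+\varrho\Gamma).$$
\end{lemma}
\begin{proof}
The trace is a nonnegative harmonic function of $z$. The first bound thus follows from the Poisson formula and Harnack's inequality.

By \eqref{ward}, $\Im z\,\|G_z\Psi\|_2^2\le\tr(\Psi^*\Im G_z\Psi)$, where the norm is that of a map into $L^2(W)$. Also $G_z-G_{z'}=(z-z')G_zWG_{z'}$. So moving $z$ from $v+iy$ to $v+2iy$, or from $v+i\varrho$ to $v_0+i\varrho$, changes $\Psi^TG_z\Psi$ by at most $C\mathsf J$ in mean trace norm. The same holds for moving from $v$ to $v+iy$ when $y\le\min(\varrho,1/\Gamma)$, since then $\|G_v\Psi\|_2\le2\|G_{v+iy}\Psi\|_2$. We need $O(\log(2+\varrho\Gamma))$ such moves.
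\end{proof}

\section{Replacing one absorber}\label{sec-close}

In this section we rescale so that the disc of interest is $b=B(0,1)$, and write $g(x,y)=\frac1{2\pi}\log\frac1{|x-y|}$. The parameters satisfy
\begin{equation}\label{par}
\log(1/a)\le\Lambda,\qquad \eps\le\Lambda^{-2},\qquad m\le\eps,\qquad \eps'\le m^{n_1},\qquad a\le\eps',
\end{equation}
where $\Lambda$ is large and $n_1$ is a large constant depending only on $\beta$. We assume the following.
\begin{itemize}
\item[(A1)] $\nu$ is passive, $A(b)=0$, and $0\le W\le|\nu|$ is supported in $b$. For $|z|\le2m$, the measure $\nu+zW$ is weak in $b$, and for this measure $\frac12b$ is $\Lambda^{-1}$-controlled by $W$.
\item[(A2)] For real $|v|\le m$, the Green function $G_v$ of $\nu+vW$ satisfies $|G_v-g|\le\Lambda/a$ on $b\times b$.
\item[(A3)] $\sigma$ and $\omega$ are admissible probability measures on $B(0,\eps)$ and $B(0,\eps')$. The operator $g$ has norm at most $\Lambda$ on $L^2(\sigma)$ and on $L^2(\omega)$. Its compression $g^\perp$ to the mean zero functions in $L^2(\omega)$ has top eigenvalue $x_1\ge1$, with a unit eigenvector $e$ such that $|\langle e,g1\rangle|\ge1$.
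\end{itemize}

\subsection{The jump}

In $L^2(\omega)$, let $p$ be the mean zero part of $g1$. By Schur's formula,
$$\xi(x):=\langle1,(x-g)^{-1}1\rangle^{-1}=x-\langle1,g1\rangle-\langle p,(x-g^\perp)^{-1}p\rangle.$$
By (A3), $\xi$ increases from $-\infty$ to $\infty$ on $(x_1,\infty)$. On this interval, $|\xi(x)|\le2/m$ implies $x_1+m/4\le x\le4/m$.

Fix a smooth $\varphi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes off $[-2,2]$. Put
$$w_0(x)=\frac{\varphi(mx)}{1+a^2x^2},\qquad w_1(x)=w_0(\xi(x))\,\xi'(x)\,1_{x>x_1}.$$
Then $\int w_1=\int w_0$. Also $\|w_1\|_{C^2}\le m^{-C}$, with $C$ absolute.

The \emph{jump} is the random real measure that equals
\begin{itemize}
\item $\sigma/x$, with density $\frac a\pi\big(\frac1{1+a^2x^2}-w_0(x)\big)$ in $x$ (a \emph{small} jump);
\item $\omega/x$, with density $\frac a\pi w_1(x)$ in $x$ (a \emph{large} jump).
\end{itemize}
A small jump is $\theta\sigma$ with $|\theta|\le m$, and $|\theta|\le a$ with probability $1/2$. A large jump is a positive measure, and occurs with probability at most $Ca/m$.

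Let $v$ be uniform on an interval of length at least $m$ inside $[-m,m]$, independent of the jump. Let $u$ be bounded, and equal to a constant $u_b$ on $b$. Put
$$I_v=\int(u(y)-u_b)^2\sup_b|G_v(\cdot,y)|^2A(dy).$$

\begin{prop}\label{close}
Let $\cE_{\rm cl}$ and $\cE_{\rm op}$ be the energies \eqref{energy} of $\nu+vW+\text{\rm jump}$ and of $\nu+vW+ia\sigma$. Then
$$\E\,\cE_{\rm cl}\le\E\,\cE_{\rm op}+C\Lambda^3\eps^{\beta/4}\,a\,\E I_v.$$
\end{prop}

\subsection{Proof of Proposition \ref{close}}

We may take $u_b=0$. All operators $\cG$ below act on $L^2(A)$, where $A=\Im\nu$. By \eqref{ward}, each of the two energies equals
$$2\tr(u\,\Im\cG\,u)-2\mathcal Q(\cG),\qquad\text{where }\mathcal Q(Y)=\tr(uYuY^*).$$
Put $Y=\cG_{\rm cl}-\cG_{\rm op}$, and let $\E'$ denote the average over the jump with $v$ fixed. Since $\|\cG_{\rm op}\|\le1$, expanding the square gives
\begin{equation}\label{expand}
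\E'\cE_{\rm cl}-\cE_{\rm op}\le6\|u(\E'Y)u\|_1-2\E'\mathcal Q(Y).
\end{equation}

For $\eta\in\{\sigma,\omega\}$, let $\eps_\eta\in\{\eps,\eps'\}$ be the corresponding radius. Let $K$ on $L^2(\eta)$ and $B:L^2(\eta)\to L^2(A)$ have kernel $G_v$. Adding $\eta/x$ to $\nu+vW$, where $\Im x=-y\le0$, changes $\cG$ by
$$Y_\eta(x)=BT(x)B^T,\qquad T(x)=(x-K)^{-1}.$$
By \eqref{ward}, $B^T\bar B=\Im K$. Therefore
\begin{equation}\label{T}
\|T\|\le1/y,\qquad TB^T\bar BT^*\le\Im T,\qquad\int_{\mathbb R}\Im T(x)\,dx\le\pi,
\end{equation}
the last because $T$ is holomorphic in the lower half-plane, $\Im T\ge0$, and $T\sim1/x$ at infinity. Let $\mathsf b=uG_v(0,\cdot)$. By \eqref{holder},
\begin{equation}\label{B}
\|uB\|_2^2\le I_v,\qquad uB=\mathsf b\otimes1+B',\qquad\|B'\|_2^2\le C\eps_\eta^{2\beta}I_v.
\end{equation}

\medskip\noindent\textbf{Step 1: the quadratic term is almost nonnegative.}
Since $Y$ is symmetric, $\mathcal Q(Y)=\langle uY,(uY)^T\rangle$ in the Hilbert--Schmidt inner product. We have $uY=Z_{\rm cl}-Z_{\rm op}$, where each $Z$ has the form $uBTB^T$ (with $x=-i/a$ for $Z_{\rm op}$). Write $Z'=B'TB^T$. Then $uY$ equals $Z'_{\rm cl}-Z'_{\rm op}$ plus an operator of the form $\mathsf b\otimes\mathsf y$. The point is that
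$$\langle\mathsf b\otimes\mathsf y,\mathsf y\otimes\mathsf b\rangle=|\langle\mathsf b,\mathsf y\rangle|^2\ge0.$$
Hence $\mathcal Q(Y)\ge-C(Z_1Z_2+Z_2^2)$, where $Z_1=\|Z_{\rm cl}\|_2+\|Z_{\rm op}\|_2$ and $Z_2=\|Z'_{\rm cl}\|_2+\|Z'_{\rm op}\|_2$.

By \eqref{T} and \eqref{B}, $\|Z_{\rm op}\|_2^2\le aI_v$ and $\|Z'_{\rm op}\|_2^2\le Ca\eps^{2\beta}I_v$. The same bounds hold for the second moments of $Z_{\rm cl}$ and $Z'_{\rm cl}$ over small jumps. Over large jumps the bounds are $am^{-C}I_v$ and $am^{-C}\eps'^{2\beta}I_v$, and that event has probability at most $Ca/m$. Cauchy--Schwarz on each event, and \eqref{par}, give
\begin{equation}\label{quad}
\E'\mathcal Q(Y)\ge-C\eps^\beta aI_v.
\end{equation}

\medskip\noindent\textbf{Step 2: the linear term as an area integral.}
Put $\cY(\eta,w)=\lim_{y\downarrow0}\int w(x)\,uY_\eta(x-iy)u\,dx$. The Poisson formula at the point $-i/a$ gives
\begin{equation}\label{lin}
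u(\E'Y)u=\tfrac a\pi\big(\cY(\omega,w_1)-\cY(\sigma,w_0)\big).
\end{equation}
We use the Helffer--Sj\"ostrand extension $\tilde w(x-iy)=(w(x)-iyw'(x))\varphi(y/\mathsf h)$, with $\mathsf h=1/m$ for $w_0$ and $\mathsf h=1$ for $w_1$. By Stokes' formula, $\cY(\eta,w)$ is a constant times the area integral of $\bar\partial\tilde w\,uY_\eta u$ over the lower half-plane. The same formula applies to any holomorphic integrand of size $O(1/y)$. For $0\le p\le3/2$,
\begin{equation}\label{HS}
\iint|\bar\partial\tilde w_0|\,y^{-p}\le Cm^{p-1},\qquad\iint|\bar\partial\tilde w_1|\,y^{-p}\le m^{-C_0},
\end{equation}
with $C_0$ absolute.

\medskip\noindent\textbf{Step 3: values of $v$ without a sharp resonance.}
Let $X_v=1+\|G_v\|_{L^2(b/8\times b/8)}$, with respect to Lebesgue measure. Apply Lemma \ref{sample}(a), for Lebesgue measure, and \eqref{holder} to $G_v-g_b$ in each variable. This gives
$$K=g+R\,1\otimes1+O(X_v\eps_\eta^\beta),\qquad R=(G_v-g)(0,0).$$
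Here $R$ does not depend on $\eta$. By \eqref{ward}, either $\Im R>0$, or $\Im R=0$ and $\mathsf b=0$.

Two operators with nonnegative imaginary parts, at distance $\delta$, have resolvents at $x$ that differ by at most $\min(2/y,\delta/y^2)\le2\delta^{1/2}y^{-3/2}$. On $L^2(\omega)$ we have $\langle1,(x-g-R\,1\otimes1)^{-1}1\rangle=(\xi(x)-R)^{-1}$. If $g$ is dropped, on either space, the corresponding value is $(x-R)^{-1}$. Put
$$\Phi=\mathsf b\otimes\mathsf b\int\frac{w_0(x)}{x-R}\,dx=\mathsf b\otimes\mathsf b\int\frac{w_1(x)}{\xi(x)-R}\,dx.$$
Using \eqref{B} and \eqref{HS}, we obtain
\begin{align}
\|\cY(\eta,w_0)-\Phi\|_1&\le C\big(\eps_\eta^\beta+(mX_v\eps_\eta^\beta)^{1/2}+(m\Lambda)^{1/2}\big)I_v,\label{reg0}\\
\|\cY(\omega,w_1)-\Phi\|_1&\le Cm^{-C_0}(X_v\eps'^\beta)^{1/2}I_v.\label{reg1}
\end{align}

\medskip\noindent\textbf{Step 4: the other values of $v$.}
Fix an interval $I$ of length $2\varrho$ in the range of $v$, and use the notation of Lemma \ref{avg}. By (A1) and Lemma \ref{sample}(b), $|G_*-g|\le C\Lambda/\varrho$ on $\frac18b\times\frac18b$. Apply Lemma \ref{avg} to the inclusion of $L^2(b/8)$, with $\Gamma=C\Lambda/a$ from (A2). We get
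\begin{equation}\label{X}
\E_IX_v\le C\Lambda^2/\varrho.
\end{equation}
Define
$$I_*=\int u(y)^2\Big(\|G_*(\cdot,y)\|_{L^2(W)}^2+\sup_{b/8}|G_*(\cdot,y)|^2\Big)A(dy).$$
Since $\|G_*\|\le1/\varrho$ on $L^2(W)$, the resolvent identity and (A1) give $I_*\le C\Lambda I_v$ for every $v\in I$.

Let $G'$ be the Green operator of $\nu+vW+\eta/x$, with $y>0$. With $U=\eta/x+(v-v_0-i\varrho)W$, we have
$$G'-G_*=G_*(U+UG'U)G_*.$$
The part of $U+UG'U$ that involves only $\eta$ is $T(x)$, of norm at most $1/y$. For the mixed terms, \eqref{ward} gives $\|x^{-1}G'q\|^2_{L^2(\eta)}\le y^{-1}\langle q,\Im G'q\rangle$ for every source $q$. So, with $\Psi f=\varrho WG_*(ufA)$,
$$\|u(\cG'-\cG_*)u\|_1\le C(y^{-1}+\varrho)I_*+C\tr(\Psi^*\Im G'\Psi)+C\|\Psi^TG'\Psi\|_1.$$
The map $\Psi$ does not depend on $v$. Apply Lemma \ref{avg} to the family $\nu+\eta/x+zW$. At $z=v_0+i\varrho$, both expressions involving $\Psi$ are at most $\varrho I_*$. By (A2) and \eqref{T}, we may take $\Gamma=C(\Lambda/a)^2(1+1/y)$. Hence the last two terms have mean at most $C\varrho\Lambda(1+y^{-1/2})I_*$.

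The same estimate holds without $\eta/x$. Together with \eqref{X}, this shows that for any $X>0$,
$$\E_I\big[1_{X_v>X}\|uY_\eta(x)u\|_1\big]\le C\Lambda^3\Big(\frac1{\varrho Xy}+\varrho(1+y^{-1/2})\Big)\E_II_v.$$
Integrating with \eqref{HS}, and covering the range of $v$ by intervals $I$ with bounded overlap, we find
\begin{align}
\E\big[1_{X_v>X}\|\cY(\eta,w_0)\|_1\big]&\le C\Lambda^3\Big(\frac1{\varrho X}+\frac\varrho m\Big)\E I_v,\label{irr0}\\
\E\big[1_{X_v>X}\|\cY(\omega,w_1)\|_1\big]&\le C\Lambda^3m^{-C_0}\Big(\frac1{\varrho X}+\varrho\Big)\E I_v.\label{irr1}
\end{align}

\medskip\noindent\textbf{Step 5: conclusion.}
First compare $\cY(\sigma,w_0)$ with $\cY(\omega,w_0)$. Take $\varrho=m\eps^{\beta/4}$ and $X=\eps^{-\beta/2}/m$. Use \eqref{reg0} on $\{X_v\le X\}$ and \eqref{irr0} on its complement.

Then compare $\cY(\omega,w_0)$ with $\cY(\omega,w_1)$. Take $\varrho=\eps'^{\beta/4}$ and $X=\eps'^{-\beta/2}$, and use also \eqref{reg1} and \eqref{irr1}.

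For $n_1$ large, each difference has mean trace norm at most $C\Lambda^3\eps^{\beta/4}\E I_v$. Now \eqref{expand}, \eqref{quad} and \eqref{lin} prove the proposition. \qed

\section{Ohm's law}\label{sec-ohm}

We take $x_0$ as the origin, and write $\m=E\mu$. We choose constants $L_0,L_1,\dots,L_4,D,K,k_0$ in this order, each large in terms of $\gamma$ and its predecessors. For an integer $k\ge k_0$, put
$$r=2^{-k},\quad\rho=r^{L_0},\quad\Lambda=r^{-L_1},\quad\eps=r^{L_2},\quad m=r^{L_3},\quad\eps'=r^{L_4},\quad a=r^D,\quad\ell=\log(1/\eps').$$

\subsection{Absorbers inside the field}

\textbf{Roots.} The \emph{level} of a dyadic square $Q$ is $\log E+\varkappa\log s_Q+\gamma h_{\partial Q}$, where $h_{\partial Q}$ is the average of $h$ over $\partial Q$. Start from the dyadic squares contained in $\A$ whose side $s_0$ is the largest power of $2$ below $E^{-1/11}$. Let $\Omega_E$ be the event that all of them have positive level. A Gaussian union bound gives $\P(\Omega_E)\to1$. We work on $\Omega_E$.

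Subdivide each square until its level is nonpositive, and call the final squares \emph{roots}. There are a.s.\ finitely many, because $\varkappa>2\gamma$. A dyadic subsquare of a root $Q$ has \emph{stage} $k$ if its side is $2^{-k}s_Q$. \emph{Root units} are those in which $s_Q=1$.

\medskip\noindent\textbf{Balls.} Proceed by increasing stage $k\ge k_0$, in root units. To a square $q$ of stage $k$ attach the \emph{ball} $b=B(z_q,\rho)$, unless $B(z_q,r/4)$ meets a ball of an earlier stage. The balls are disjoint; let $O$ be their union.

Let $\mathcal F$ be generated by the roots, the field off $O$ and the termination. The roots are determined by averages over curves that avoid their interiors. So, given $\mathcal F$, the fields in the balls are independent, each a Dirichlet GFF plus a harmonic function. Call their conditional laws $\Pi_b$. The measure $\m|_{O^c}$ is unchanged by resampling finitely many balls, and is thus $\mathcal F$-measurable by the zero--one law.

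\medskip\noindent\textbf{Profiles.} Use coordinates in which $b=B(0,1)$. Let $\phi_0:b\to[0,1]$ be smooth and radial, equal to $1$ on $\frac12b$ and supported in $\frac34b$. Put $\phi_1=\phi_0(\cdot/\eps)$, $z_\pm=(\pm\eps'/2,0)$ and
$$\phi_\pm(x)=\Big(\min\big(1,(\eps'^2/|x-z_\pm|)^{80}\big)-(4\eps')^{80}\Big)_+.$$
Let $\mathsf M_i=\int\phi_i\,d\m$, and set $W=\phi_0\m$, $\sigma=\phi_1\m/\mathsf M_1$ and $\sigma_\pm=\phi_\pm\m/\mathsf M_\pm$. Let $\mathcal R_b$ be the event that the following hold.
\begin{itemize}
\item[(R1)] In root units, every disc $B$ of radius $\tau\le\rho$ has $\m(B\cap b)\le\tau^{2\alpha}$, and has $\m(B)\ge\tau^{20}$ if $B\subset b$.
\item[(R2)] About each of $0,z_+,z_-$, the circle averages with radii in $[\eps'^2,\frac34]$ differ by at most $\ell$.
\item[(R3)] $\iint\log^2(|x-y|/\eps'^2)\,\sigma_\pm(dx)\sigma_\pm(dy)\le(\ell/1000)^2$.
\item[(R4)] $\log_2\mathsf M_1$ is at distance at least $r^{10}$ from the integers.
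\end{itemize}

On $\mathcal R_b$, assumption (A3) holds for $\omega=p\sigma_++(1-p)\sigma_-$ whenever $p\in[\frac15,\frac14]$. The norm bounds follow from (R1) and (R3). Furthermore, on $L^2(\omega)$,
$$2\pi g=\ell\,1\otimes1+\ell\,\mathsf D+g',\qquad\|g'\|\le\ell/500,$$
where $\mathsf D$ has kernel $1$ for two points in the same half of the dumbbell, and $0$ otherwise. The compression of $\mathsf D$ has rank one. Its eigenvalue is $2p(1-p)\ge0.32$, and its eigenvector $e_0$ has $|\langle e_0,\mathsf D1\rangle|=\sqrt{p(1-p)}(1-2p)\ge0.2$. The perturbation $g'$ changes these quantities by at most $0.03$, which gives (A3).

\medskip\noindent\textbf{The kernel.} For a field in $\mathcal R_b$, put $\hat{\mathsf M}=2^{\lfloor\log_2\mathsf M_1\rfloor}$ and $(a_b,m_b)=(a,m)\mathsf M_1/\hat{\mathsf M}$. Choose $v\in[-m,m]$ and $p\in[\frac15,\frac14]$ uniformly. Then choose the jump of Section \ref{sec-close}, with parameters $a_b,m_b$. The measure $\m+vW+\text{jump}$ equals $e^{\gamma f}\m$ for a Lipschitz function $f$ supported in $b$. Let $\mathcal K$ be the Markov kernel $h\mapsto h+f$.

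\begin{lemma}\label{dom}
We have $(\Pi_b|_{\mathcal R_b})\mathcal K\le(1+r^{10})\Pi_b$.
\end{lemma}
\begin{proof}
For a fixed $f$, the image of $\Pi_b$ under $h\mapsto h+f$ has density $\exp((h,f)_\nabla+\frac12(f,f)_\nabla)$ at the point $h+f$.

For a small jump, $\gamma f=\log(1+v\phi_0+t\phi_1)$. Here $|v|,|t|\le r^{20}$ by (R1), and the law of $(v,t)$ depends on the field only through $\hat{\mathsf M}$. By (R4) the shift preserves $\hat{\mathsf M}$, so only one value of $\hat{\mathsf M}$ contributes to each output. The function $f$ is radial, with $\int|\Delta f|\le Cr^{20}$. By (R2), the density is at most $1+Cr^{20}\ell$.

For a large jump, $\gamma f=\log(1+v\phi_0+\theta_+\phi_++\theta_-\phi_-)$, where
$$\theta_+=\frac p{x\mathsf M_+},\qquad\theta_-=\frac{1-p}{x\mathsf M_-}.$$
By (R1), both lie in $[0,\eps'^{-41}]$, and their joint density is at most $am^{-C}$, whatever the field. The function $f$ is a sum of three radial functions. The two centered at $z_\pm$ have, as functions of the log-radius, slopes of bounded total variation, supported on an interval of length at most $\ell$. Thus $(f,f)_\nabla\le C\ell$, and $|(h,f)_\nabla|\le C\ell$ by (R2). The total contribution is at most $a\eps'^{-C}\Pi_b\le r^{20}\Pi_b$.
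\end{proof}

We may therefore sample the balls independently, given $\mathcal F$, as follows. Declare $b$ \emph{regular} with probability $\Pi_b(\mathcal R_b)/(1+r^{10})$. If it is regular, draw a preliminary field from $\Pi_b(\cdot\mid\mathcal R_b)$, with measure $\m^0$, and apply $\mathcal K$. Otherwise draw the field from the normalized remainder in Lemma \ref{dom}. The result has exactly the law of $h$. From now on, $W,\sigma,\omega$ refer to $\m^0$.

A square $q$ of stage at least $k_0$ is \emph{good} if, for each dyadic $q'\subset q$, of stage $j$ say, we have $\m(q'\setminus O)\le2^{-2\alpha j}$ and the ball of $q'$, if any, is regular. A ball is \emph{active} if its square is good. This depends only on $\mathcal F$ and on the list of regular balls. An active ball has two states:
$$\text{\emph{open}: }\m^0+vW+ia_b\sigma,\qquad\qquad\text{\emph{closed}: }\m^0+vW+\text{jump}=\m|_b.$$
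A \emph{configuration} is the measure equal to $\nu_0$ off $\A$, to one of these states in each active ball, and to $\m$ elsewhere in $\A$. All configurations are passive; admissibility follows from \eqref{frost} below.

\begin{lemma}\label{control}
Let $B$ be a disc of radius $t$. Suppose that the roots meeting $B$ have sides in $[2^{k_0}t,s]$, and that all dyadic squares of side at most $t$ meeting $B$ are good. Suppose also that the balls meeting $B$ are active and have total radius at most $2^{-k_0}t$. Finally, suppose that those whose squares have side at most $t$ are open, and that the others carry measures of modulus at most $4\m^0$. Then $B$ is $c(t/s)^D$-controlled by the absorption.
\end{lemma}
\begin{proof}
In root units, a disc of radius $\tau$ meets $O(1+(\tau2^j)^2)$ balls of stage $j$. By (R1), their preliminary measures give the disc total mass at most
\begin{equation}\label{frost}
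C\sum_j(1+(\tau2^j)^2)\min(\tau,2^{-L_0j})^{2\alpha}\le C\tau^\alpha.
\end{equation}
Goodness bounds the mass off $O$. Since $a_b\sigma\le\m^0$, the configuration is weak in $B$.

Let $c_0$ be as in Lemma \ref{sample}(a). By the bound on the total radius, there is a concentric circle of radius in $[t/2,t]$ whose distance from the center of each ball meeting $B$ is at least $100/c_0$ times that ball's radius. Let $x$ lie inside this circle, at distance $d$ from it. Take a dyadic square $q\ni x$ with side in $(c_0d/4,c_0d/2]$.

Earlier balls of the same root are centered at vertices of the grid of $q$. So one can meet $B(z_q,s_q/4)$ only if its radius is at least $c_0d/10$. Our choice of circle rules this out. Hence $q$ has a ball. That ball is open, and gives $B(x,c_0d)$ absorption at least $(s_q/s)^D$. Lemma \ref{sample}(a) finishes the proof.
\end{proof}

\subsection{Bad regions are sparse}

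Let $\A'=\{2R_1\le|x|\le R_2/2\}$. Call a root $Q$ \emph{dominant} if $2Q$ meets $\A'$ and all roots meeting $9Q$ have side at most $32s_Q$. Starting from any root that meets $\A'$, pass repeatedly to a root violating the last condition. The sides grow by a factor of at least $64$ at each step. Summing the displacements shows that the squares $2Q$, for $Q$ dominant, cover $\A'$.

For a dominant root $Q$ of side $s$, let $n(Q)$ be the least $n\ge k_0$ with the following property. There are $K$ discs of radius $s/(100K)$ such that each dyadic square of side $2^{-2n}s$ meeting $5Q$ either lies in one of these discs, or is good and lies in a root of side at least $2^{-n}s$.

\begin{lemma}\label{index}
For large $E$, we have $\E\big[1_{\Omega_E}\sum_{Q\ \rm dominant}s_Q^2|z_Q|^{-2}2^{7Dn(Q)}\big]\le CM$.
\end{lemma}
\begin{proof}
Given $\mathcal F$, the set of irregular balls is stochastically dominated by the set of balls where either $h\notin\mathcal R_b$, or an independent coin of probability $r^{10}$ comes up. Since $n(Q)$ is increasing in this set, we may use the latter set instead.

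Fix a dyadic square $Q$ of side $s\le s_0$ near $\A'$. Let $Y=h_{20s}(z_Q)$ and $\mathsf x=\log E+\varkappa\log s+\gamma Y$. An \emph{$n$-defect} is any of the following, located in $6Q$.
\begin{enumerate}
\item A dyadic square of side $2^{-n}s$ with positive level.
\item A disc of radius $\tau s$, with $\tau\le2^{-2n}$, whose $\m$-mass is not in $[\tau^{10},c\tau^{2\alpha}]$.
\item A failure of (R2), (R3), (R4) or the coin, for a ball that would be attached to a square of side at most $2^{-2n}s$ by a root of any side in $[2^{-n}s,32s]$.
\end{enumerate}
Suppose $Q$ is dominant. A square of side $2^{-2n}s$ with no defect within distance $2^{2-n}s$ lies in a root of side at least $2^{-n}s$, and is good. To check (R1), note that $\tau s$ is $\tau'\le2^{-n}$ in root units, with $\tau'^2\le\tau\le32\tau'$. So if $n(Q)>n$, then a greedy choice gives $K$ disjoint discs of radius $s/(1000K)$, each with a defect in its central half. They can be taken from a fixed family of $C_K$ discs.

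Condition on the field outside $K$ such discs. Suppose that $|\mathsf x|\le\varepsilon n$, and that the harmonic extensions differ from $Y$ by at most $\varepsilon n$ on the central three quarters of the discs. Here $\varepsilon=\varepsilon(\gamma)$ is small. The discs are then independent. We claim that each has a defect with probability at most $C_K2^{-cn}$, with $c$ independent of $K$.

For type 1, this is a Gaussian union bound, since $\varkappa>2\gamma$. For type 2, use \eqref{mom}, with the $p$ that defines $\alpha$ and with $p=-1$. For type 3, there are $O(4^j)$ squares of side $2^{-j}s$, where $j\ge2n$, and each has stage at least $j/2$. So it suffices that each condition fail with probability $O(r^{10})$.
\begin{itemize}
\item For (R2), this is a Brownian maximal inequality.
\item For (R4), the Gaussian coefficient of $\phi_0$ shifts $\log\mathsf M_1$, which therefore has a bounded density.
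\item For (R3), center at $z_\pm$, rescale by $\eps'^{-2}$, and normalize $\mu$ by the circle average at that scale. Call the result $\hat\mu$. Let $\Xi\ge2$ be the least number for which $\int\phi_\pm d\hat\mu\ge1/\Xi$, $\int|x|\phi_\pm d\hat\mu\le\Xi$, and $(\phi_\pm\hat\mu)(B(x,\tau))\le\Xi\tau^\alpha$ for all $x,\tau$. Apply \eqref{mom} on dyadic annuli, and use the decay $|x|^{-80}$ of $\phi_\pm$. This shows that $\Xi$ has a bounded positive moment. The integral in (R3) is at most $C\log^2\Xi$. So (R3) fails with probability at most $C\eps'^{c}\leq Cr^{10}$.
\end{itemize}

On $B(z_Q,20s)$, the covariance of $h-Y$ with $Y$ is $O(s)$. Also $|Y|\le C(|\mathsf x|+\log(1/s))$. Conditioning on $\mathsf x$ therefore shifts $h-Y$ by only $o(1)(1+|\mathsf x|)$. By Gaussian concentration, our assumption on the harmonic extensions fails with conditional probability at most $C_Ke^{-c_Kn^2}$. Thus
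$$\P(Q\text{ dominant},\,n(Q)>n\mid\mathsf x)\le C_K2^{-cKn}\qquad\text{for }n\ge\max(k_0,|\mathsf x|/\varepsilon).$$
If $Q$ is a root, its level is nonpositive and that of its parent is positive. This has conditional probability at most $Ce^{-c\mathsf x^2}$. For $K$ large, Cauchy--Schwarz yields
$$\E[1_{\Omega_E}1_{Q\ \rm dominant}2^{7Dn(Q)}\mid\mathsf x]\le Ce^{-c\mathsf x^2}.$$
For $s=e^{-t}$, the variable $\mathsf x$ is Gaussian, with mean $\log E-\varkappa t$ and variance $\gamma^2t+O(1)$. Hence $\E e^{-c\mathsf x^2}$ has a bounded sum over the dyadic squares containing a given point. Integrate this against $dx/|x|^2$ over $\A$.
\end{proof}

\subsection{The test function and the initial energy}

Let $Q$ be dominant, and put $s=s_Q$, $n=n(Q)$ and $t=2^{-3n}s$. From the interior of $4Q$ remove the following closed discs:
\begin{itemize}
\item the doubles of the $K$ discs in the definition of $n(Q)$;
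\item the $20t$-neighborhoods of all balls meeting $6Q$ whose squares have side greater than $2^{-2n}s$.
\end{itemize}
Call what remains $\cU_Q$.

\emph{Every path from $2Q$ to $\partial(4Q)$ has length at least $s/2$ in $\cU_Q$.} To see this, minimize the length in $\cU_Q$ plus $\delta$ times the total length. A minimizer has total length $\mathsf L\ge s$, and meets each removed disc in a single chord. The first $K$ discs account for length at most $s/25$.

Group the other discs by the stage $k$ if the ball's radius is at least $20t$. Otherwise group them by the side $2^{-j}s$ of the square, where $j<2n$. Within a group the squares are disjoint, and a path that meets a disc travels at least a quarter of the side inside that square. So these chords have total length at most
$$C\mathsf L\Big(\sum_{k\ge k_0}2^{-(L_0-1)k}+\sum_{j<2n}2^{j-3n}\Big)\le\mathsf L/10.$$
Letting $\delta\to0$ proves the claim.

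Put $\cU=\bigcup_Q\cU_Q$. A path crossing $\A'$ is covered, within $\A'$, by squares $2Q$ that it meets. Choose among them a subfamily with the squares $4Q$ disjoint and the squares $12Q$ still covering. This shows that the path has length at least $cM$ in the metric $1_\cU|dx|/|x|$. Let $u$ be the distance from $B(0,R_1)$ in this metric, divided by $cM$ and truncated at $1$. Then
\begin{equation}\label{u}
u=0\text{ inside }\A,\qquad u=1\text{ outside }\A,\qquad|\nabla u|\le\frac{C}{M|x|}1_{\overline\cU}.
\end{equation}
Let $\bar u$ equal $u$, except that on each active ball it is constant and equal to the value of $u$ at the center. Both functions depend only on $\mathcal F$ and the list of regular balls.

\begin{lemma}\label{init}
When all active balls are open,
$$\cE(\bar u)\le\frac CM+\frac C{M^2}\sum_{Q\ \rm dominant}s_Q^2|z_Q|^{-2}2^{7Dn(Q)}.$$
\end{lemma}
\begin{proof}
For each dominant $Q$, take the dyadic squares $P$ of side $2^{-3n(Q)}s_Q$ that meet $\overline{\cU_Q}$. Let $\mathcal P$ be the set of all these squares, and put $B_P=B(z_P,10s_P)$. Let $k(P)$ be the largest stage of a square of side $s_P$ meeting $B_P$. Then $k(P)\le3n(Q)+5$.

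The disc $B_P$ meets only active balls, whose squares have side at most $2^{-2n(Q)}s_Q$ and stage at least $n(Q)$. Summing their radii shows that Lemma \ref{control} applies. So $B_P$ is $c2^{-Dk(P)}$-controlled.

For $x\in\overline\cU$, choose $P\ni x$ and put $\Theta(x)=2^{(D+1)k(P)}$. For $\psi=G(fA)$, Lemma \ref{sample}(b) gives
\begin{equation}\label{op}
\int_{\overline\cU}\Theta^{-1}|\nabla\psi|^2\le C\sum_{P\in\mathcal P}2^{-k(P)}\int_{B_P}(|\psi|^2+|f|^2)dA\le C\|f\|_{L^2(A)}^2.
\end{equation}
Here we used $\|\cG\|\le1$. We also used that a point lies in boundedly many $B_P$ of each size, and that $k(P)$ is at least the stage of that size in the point's root.

Let $\psi'=G(f'A)$. Testing the equation for $\psi$ against $u\psi'$, and conversely, gives
$$\iint(u(x)-u(y))G(x,y)f(x)f'(y)A(dx)A(dy)=\int\nabla u\cdot(\psi'\nabla\psi-\psi\nabla\psi').$$
In each term on the right, bound the factor with a gradient in operator norm by \eqref{op}. Bound the other factor in Hilbert--Schmidt norm by \eqref{ward}. We obtain
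$$\cE(u)\le C\int\Theta(x)|\nabla u(x)|^2\Im G(x,x)\,dx.$$
Since $\Im G(x,x)\le C\Theta(x)$ by Lemma \ref{sample}(b), this is bounded by the second term in the statement.

Finally, $\cE(u-\bar u)\le4\int(u-\bar u)^2\Im G(x,x)A(dx)$. For an active ball $b$ with square $q$, Lemmas \ref{control} and \ref{sample}(b), applied to $B(z_q,s_q/4)$, give $a_b\Im G(x,x)\le C$ on $b$. By \eqref{u}, the squared oscillations of $u$ over the balls sum to at most $C/M$.
\end{proof}

\subsection{Proof of Theorem \ref{ohm}}

Condition on $\mathcal F$, the list of regular balls, and the field in the inactive balls. We close the active balls one stage at a time. Let $F_k$ be the conditional mean of $\cE(\bar u)$ when exactly the stages below $k$ are closed.

Consider an active ball $b$ of stage $k$, with square $q$. Let all later stages be open, and let the other balls of stage $k$ be in arbitrary states. Put $B=B(z_q,s_q/4)$ and $B'=\frac14B$. These discs meet no other ball of stage at most $k$.

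Give $b$ the measure $\m^0+vW+\vartheta\sigma$, where $|\vartheta|\le a_b$ and $\Im\vartheta\ge0$. By Lemma \ref{control}, both $B$ and $B'$ are $ca$-controlled. Taking $\vartheta=0$ and using Lemma \ref{sample}(b) gives (A2). Assumption (A1) follows from (R1) and Lemma \ref{sample}(a). We have already checked (A3), and \eqref{par} holds by our choice of exponents.

Let $e_b(\vartheta)$ be the part of the integral \eqref{energy}, for $\bar u$, over $x\in B'$. Let $o_b$ be the oscillation of $u$ on $q$. We claim that
\begin{equation}\label{local}
aI_v\le C(e_b(\vartheta)+o_b^2).
\end{equation}
Write $G^\vartheta$ for the present Green function. By Lemma \ref{sample}(b), $\int|G_v(x,\cdot)|d\sigma\le C/a$ on $b$. The resolvent identity therefore gives $\sup_b|G_v(\cdot,y)|\le C\sup_b|G^\vartheta(\cdot,y)|$.

For $y\notin B'$, control bounds the square of the right side by $Ca^{-1}\int_{B'}|G^\vartheta(x,y)|^2A(dx)$. Replacing $\bar u_b$ by $\bar u(x)$ in the weight costs at most $Co_b^2\int_{B'}\Im G^\vartheta(x,x)A(dx)$. This is at most $Co_b^2$, because $A(B')\le Ca$. For $y\in B'$ in a ball of stage $j>k$, we have $\sup_b|G_v(\cdot,y)|\le C/a+Cj$. So these $y$ contribute at most $Co_b^2$ to $aI_v$. This proves \eqref{local}.

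Apply \eqref{local} to the open state, and to the closed state on the event of a small jump with $|\theta|\le a_b$, which has probability $1/2$. Proposition \ref{close} then gives, for $k_0$ large,
$$\E[\cE\mid b\text{ closed}]-\E[\cE\mid b\text{ open}]\le2^{-k}\min\big(\E[e_b\mid b\text{ open}],\E[e_b\mid b\text{ closed}]\big)+2^{-k}o_b^2.$$
Now close the finitely many active balls of stage $k$ independently with probability $t$, and let $F(t)$ be the mean energy. The derivative $F'(t)$ is the sum over $b$ of the differences above. The discs $B'$ are disjoint, so $\sum_be_b\le\cE$. Also $\sum_bo_b^2\le C/M$ by \eqref{u}. Therefore $F'(t)\le2^{-k}(F(t)+C/M)$. By Gr\"onwall's inequality,
$$\sup_kF_k\le C(F_{k_0}+1/M).$$

As $k\to\infty$, the configuration converges in total variation to $\nu_0+E\mu|_\A$. The configurations are dominated by a single admissible measure. Hence they converge as forms on $H_0^1$, and their Green operators converge in norm on $L^2(A_0)$. By lower semicontinuity of the Hilbert--Schmidt norm, \eqref{u} and Fatou's lemma, the conditional mean of $\cT$ is at most $2\sup_kF_k$. Lemmas \ref{init} and \ref{index} complete the proof. \qed

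\section{Eigenvalue spacings}\label{sec-space}

We now prove Theorem \ref{main}. Fix $L$, and let $\delta>0$ be small. Take an integer $J\ge1/\delta$ so large that $\P(\mu(\V)>\delta J)\le\delta$. We then take $M$ large, and finally let $N\to\infty$.

\subsection{A change of law}

Choose $J$ disjoint closed discs in $\V$, and in each a concentric annulus $\A_j$ of modulus $M$. Let $\chi_j\ge0$ be a nonzero smooth function supported in the inner disc of $\A_j$. Put $\sigma_j=\chi_j\mu/\int\chi_jd\mu$ and
$$\mu_\vartheta=\mu+\sum_{j=1}^J(1+\vartheta_j)\sigma_j.$$
Let the $\vartheta_j$ be independent of $h$ and of each other, and uniform on $[-\delta,\delta]$.

The measure $\mu_\vartheta$ is the LQG measure of $h+\gamma^{-1}\log(1+\sum\theta_j\chi_j)$, where $\theta$ has a conditional density given $h$. By the Cameron--Martin theorem, the law of $\mu_\vartheta$ is absolutely continuous with respect to that of $\mu$. This remains true for any other density of $\vartheta$ on $(-1,\infty)^J$.

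Let $\mathcal N_\vartheta(E)$ count the eigenvalues of $\mu_\vartheta$ up to $E$. It is increasing in each $\vartheta_j$. So \eqref{weyl} implies
\begin{equation}\label{uweyl}
\sup_{|\vartheta|_\infty\le1/2}\big|\mathcal N_\vartheta(E)/E-c_\gamma\mu_\vartheta(\V)\big|\to0\quad\text{in probability}.
\end{equation}

\subsection{Decoupling}

Put $\kappa=L/(2c_\gamma J)$ and $\sigma=\sum\sigma_j$. Let $Z$ be $2i\kappa$ times the Green operator of $E\mu_\vartheta+i\kappa\sigma$, acting on $L^2(\sigma)$. Let $Z_j$ be $2i\kappa$ times the Green operator of $E\mu_\vartheta+i\kappa\sigma_j$, acting on $L^2(\sigma_j)$.

The operator $Z_j$ is a bounded holomorphic function of the $\vartheta_l$, $l\ne j$, in the upper half-plane. Let $\bar Z_j$ be its value when all of these equal $i$. Given $h$, it depends only on $\vartheta_j$. Define
$$\mathcal D=\Big\|Z-\bigoplus_j\bar Z_j\Big\|_2^2+\sum_j\|Z_j-\bar Z_j\|_2^2.$$

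\begin{lemma}\label{dec}
Let $\Omega$ be the intersection of the events $\Omega_E$ for the annuli $\A_j$. For large $E$, we have $\E[\mathcal D1_\Omega]\le C(J,\delta)/M$.
\end{lemma}
\begin{proof}
By \eqref{ward}, $\|Z_j\|_2^2+\cT_j=-2\tr\Re Z_j$, where $\cT_j$ is the transmission through $\A_j$ for the given complex $\vartheta$. Fix $y\in[0,\frac12]$. Let each $\vartheta_l$, $l\ne j$, be $iy$ plus an independent Cauchy variable of width $1-y$. Then $Z_j$ has mean $\bar Z_j$, and so
$$\E_\vartheta\|Z_j-\bar Z_j\|_2^2+\E_\vartheta\cT_j=\bar\cT_j,$$
where $\bar\cT_j$ is the value of $\cT_j$ at $\vartheta_l=i$. Theorem \ref{ohm} gives $\E[\bar\cT_j1_\Omega]\le C/M$.

Take $y=0$, and then $y=\kappa/E$. In the second case $Z_j$ is the $j$th diagonal block of $Z$, and $\cT_j$ is the squared norm of the rest of that block column. Finally, the uniform law of the $\vartheta_l$ is at most $C(J,\delta)$ times either Cauchy law.
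\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\mathsf n(Z,t)$ count the singular values of $Z$ that are at least $2t/\sqrt{1+t^2}$. For almost every $E$, the real measure $E\mu_\vartheta$ has a Green operator. Its compressions $K$ to $L^2(\sigma)$ and $K_j$ to $L^2(\sigma_j)$ are self-adjoint, and $Z=2i\kappa K(1-i\kappa K)^{-1}$. So $\mathsf n(Z,t)$ counts the eigenvalues of $K$ of modulus at least $t/\kappa$, and likewise for $Z_j$.

Since $\sigma\le\mu_\vartheta/(1-\delta)$, it follows that $\mathsf n(Z,1-\delta)\le\mathsf N(E)$, where $\mathsf N(E)$ is the number of eigenvalues of $\mu_\vartheta$ within $\kappa/(1-\delta)^2$ of $E$.

Next, $k\ne0$ is an eigenvalue of $K_j$ exactly when $E$ becomes an eigenvalue after $\vartheta_j$ is increased by $1/(Ek)$, and the multiplicities agree. So $\mathsf n(Z_j,t)$ is the increment of $\mathcal N_\vartheta(E)$ as $\vartheta_j$ crosses an interval of length $2\kappa/(Et)$ centered at its value. Averaging over $\vartheta$ and using \eqref{uweyl},
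\begin{equation}\label{mean}
\E_\vartheta\,\mathsf n(Z_j,t)\to2c_\gamma\kappa/t=L/(Jt)\quad\text{in probability}.
\end{equation}

Put $\mathsf n_j=\mathsf n(\bar Z_j,1)$. Given $h$, these variables are independent. An operator $Y$ has at most $\|Y\|_2^2/\tau^2$ singular values that are at least $\tau$. By Weyl's inequality for singular values,
$$\mathsf n(Z_j,1+\delta)-C_\delta\mathcal D\le\mathsf n_j\le\mathsf n(Z_j,1-\delta)+C_\delta\mathcal D,\qquad\sum_j\mathsf n_j\le\mathsf N(E)+C_\delta\mathcal D.$$
The last inequality implies
\begin{equation}\label{ind}
1_{\mathsf N(E)\ge1}\le1_{\sum\mathsf n_j\ge1}+\Big(\mathsf N(E)-\sum_j\mathsf n_j+C_\delta\mathcal D\Big).
\end{equation}

Let $E_0=N/(c_\gamma J)$, and take $E$ uniform on $[0,E_0]$. Below, $O(\delta)$ may depend on $L$. Use Lemma \ref{dec}, \eqref{uweyl} and \eqref{mean}, with $M$ and then $N$ large. Outside a set of pairs $(h,E)$ of probability $O(\delta)$, all of the following hold:
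\begin{itemize}
\item $C_\delta\E_\vartheta\mathcal D\le\delta/J$;
\item $\E_\vartheta\mathsf n_j=(L+O(\delta))/J$ for each $j$;
\item $\mu(\V)\le\delta J$, and $\mathcal N_\vartheta(E_0)$ and $\mathcal N_\vartheta((1+\delta)E_0)$ equal $(1+O(\delta))N$ for all $\vartheta\in[-\delta,\delta]^J$.
\end{itemize}
The last condition depends only on $h$. It implies that the average of $\mathsf N(E)$ over $E$ is at most $L+O(\delta)$. So the bracket in \eqref{ind} has mean at most $O(\delta)$ over the good set. By independence, on the good set,
$$\P_\vartheta\Big(\sum_j\mathsf n_j=0\Big)\ge\prod_j(1-\E_\vartheta\mathsf n_j)\ge e^{-L}-O(\delta).$$
We conclude that $\P(\mathsf N(E)\ge1)\le1-e^{-L}+O(\delta)$.

Now let $\lambda_n$ and $\mathsf s_n$ refer to $\mu_\vartheta$. We have
$$\int_0^{E_0}1_{\mathsf N(E)\ge1}\,dE\ge\sum_{n:\,\lambda_{n+1}\le E_0}\min(\lambda_{n+1}-\lambda_n,2\kappa).$$
Divide by $E_0$. Outside an event of probability $O(\delta)$, we have $\mu_\vartheta(\V)=(1+O(\delta))J$, and the sum has $(1+O(\delta))N$ terms. Therefore, for all large $N$,
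$$\E\Big[\frac1N\sum_{n\le N}\min(\mathsf s_n,L)\Big]\le1-e^{-L}+O(\delta).$$
Choose $\delta$ so that the error is at most $\varepsilon/2$. By Markov's inequality, the event in Theorem \ref{main} has probability at least $\varepsilon/(2+2\varepsilon)$ under the law of $\mu_\vartheta$. That law does not depend on $N$, and is absolutely continuous with respect to the law of $\mu$. Hence the probability of the event under the law of $\mu$ stays bounded away from zero. \qed

\end{document}
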